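# The acyclic chromatic number is $o(\Delta^{4/3})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that graphs of maximum degree $\Delta$ have acyclic chromatic number $o(\Delta^{4/3})$. Earlier improvements of the 1991 bound of Alon, McDiarmid and Reed lowered only its constant factor. If every edge lies in at most $\Delta^{4/5}$ triangles, we obtain the optimal order $\Delta^{4/3}/(\log\Delta)^{1/3}$.

## 1. Introduction

A proper vertex colouring is *acyclic* if no cycle is two-coloured. Let $\chi_a(G)$ be the least number of colours in such a colouring, and let $\chi_a(\Delta)$ be its maximum over graphs of maximum degree at most $\Delta$. Answering a question of Erdős, Alon, McDiarmid and Reed [1] proved
$$c\,\frac{\Delta^{4/3}}{(\log\Delta)^{1/3}}\le\chi_a(\Delta)\le\lceil 50\Delta^{4/3}\rceil .$$
The leading constant was lowered to $6.59$ by Ndreca, Procacci and Scoppola [10], to $2.835$ by Sereni and Volec [11], and to $3/2$ by Gonçalves, Montassier and Pinlou [6]. A preprint of Kirousis and Livieratos [8] announces a further reduction of the constant. Chuet, Cohen and Pirot [2] showed that the lower bound also holds for triangle-free graphs, where the same logarithmic gap remained.

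We improve the order of magnitude.

**Theorem 1.** As $\Delta\to\infty$,
$$\chi_a(\Delta)=O\!\left(\frac{\Delta^{4/3}}{(\log\log\log\log\Delta)^{1/15}}\right)=o(\Delta^{4/3}).$$

**Theorem 2.** If $G$ has maximum degree at most $\Delta$ and every edge lies in at most $\Delta^{4/5}$ triangles, then
$$\chi_a(G)=O\!\left(\frac{\Delta^{4/3}}{(\log\Delta)^{1/3}}\right).$$

Together with [2], Theorem 2 shows that the maximum of $\chi_a$ over triangle-free graphs is $\Theta(\Delta^{4/3}/(\log\Delta)^{1/3})$. For unrestricted graphs we do not close the gap to the lower bound.

**Method.** As in [1], two vertices with many common neighbours get different colours, and the main obstacle is then the 4-cycles. We create colour classes in rounds. Pairs of vertices carry martingale weights, and a pair is disabled once giving its vertices a common colour would close a two-coloured 4-cycle. Section 3 reduces both theorems to controlling these weights in a Poisson model. Section 4 does this when triangles are few, and Section 5 does it in general.

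Martingale weights, their control by entropy, and kill-or-boost updates come from Johansson's work [7]. The sampling in Lemma 5 adapts the vertex-by-vertex process of Martinsson and Steiner [9]. Colouring by independent local samples followed by the local lemma also appears in [3]. The kernel in Section 5.4 is inspired by the Kővári–Sós–Turán argument.

## 2. Notation and tools

Throughout, $G$ has vertex set $V$ and maximum degree at most $\Delta$, where $\Delta$ is large. Logarithms are natural and implicit constants are absolute. Let $K$ lie between a large absolute constant and $(\log\Delta)^{1/3}$. Put
$$B=\Delta^{1/10000},\quad \kappa=10^{-5},\quad t=K\Delta^{2/3},\quad q=\frac{\Delta^2}{t}=\frac{\Delta^{4/3}}K,\quad d=t^2=K^3q,\quad s=K^{10}.$$
Our aim is to use $O(q)$ colours.

### Pairs

For a pair $e=uv$ of distinct vertices, let $N(e)=N(u)\cap N(v)$. Since $\sum_{e\ni v}|N(e)|\le\Delta^2$, at most $sq$ pairs at $v$ have $|N(e)|\ge t/s$. Partition $V$ into $\lceil B\rceil$ *blocks*, minimising the number of such pairs inside blocks. Each vertex then lies in at most $sq/B$ such pairs inside its own block. Order $V$ block by block.

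A pair $e$ is *forbidden* if it is an edge, or $|N(e)|>t$, or it lies inside a block and $|N(e)|\ge t/s$. Each vertex lies in at most $2q$ forbidden pairs. A non-forbidden pair with $N(e)\neq\emptyset$ is *usable*. A usable pair is *heavy* if $|N(e)|\ge t/s$, and *light* otherwise.

For usable $e$, let $\Gamma(e)$ be the set of usable pairs contained in $N(e)$. These pairs *conflict* with $e$, and the relation is symmetric. Each vertex lies in at most $t$ members of $\Gamma(e)$, and
$$|\Gamma(e)|\le d,\qquad \sum_{e\ni v}|\Gamma(e)|\le\Delta^2t=qd. \tag{1}$$

A *nearness relation* is a symmetric relation $R$ on usable pairs such that $\Gamma(e)\subseteq R(e)$, related pairs are within distance two in $G$, and
$$|R(e)|\le Bq,\qquad\text{each vertex lies in at most $Bt$ members of }R(e). \tag{2}$$

Given $R$, call $u$ *tangled* for $v,v'$ if $uv,uv'$ are heavy and either $uv'\in R(uv)$ or $|R(uv)\cap R(uv')|>q\Delta^{-1/10}$. Call $v,v'$ *close* if $v=v'$ or more than $q\Delta^{-1/10}$ vertices are tangled for them.

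By (2), $\sum_{v'}|R(uv)\cap R(uv')|\le B^2qt$. So for fixed $u,v$, at most $2B^2t\Delta^{1/10}$ choices of $v'$ make $u$ tangled. Hence each vertex is close to at most $1+2sB^2t\Delta^{1/5}\le\Delta$ vertices.

### Probability

We use Freedman's inequality [5]. If a martingale starts at $0$, has increments at most $b$ in absolute value, and has conditional variances summing to at most $\sigma^2$, then its final value exceeds $x$ in absolute value with probability at most $2\exp(-x^2/(2\sigma^2+2bx))$.

Call an event *negligible* if it has probability at most $\exp(-\Delta^{1/12})$. We will repeatedly have $\Delta^{O(1)}$ negligible events for each vertex, each determined by independent variables located within distance $O(B)$ of that vertex. The dependency degree is then $\Delta^{O(B)}$, so the Lovász Local Lemma [4] lets us avoid all these events.

**Lemma 3.** Let $Y_1,\dots,Y_m$ be independent random sets, and let $F(Y_1,\dots,Y_m)\in[-1,1]$. Suppose that replacing $Y_i$ by $\emptyset$ always changes $F$ by at most $X_i=X_i(Y_i)$, where $X_i(\emptyset)=0$. If
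$$\sum_i\mathbb EX_i\le\Delta^{1/100}\quad\text{and}\quad\sum_i\mathbb P(X_i>\Delta^{-1/4})\le\exp(-\Delta^{1/11}),$$
then the event $|F-\mathbb EF|>\Delta^{-1/18}$ is negligible.

*Proof.* Replace $Y_i$ by $\emptyset$ whenever $X_i>\Delta^{-1/4}$. This alters $F$ with probability at most $\exp(-\Delta^{1/11})$. The Doob martingale of the new function has increments at most $2\Delta^{-1/4}$. Its $i$th conditional variance is at most $\Delta^{-1/4}\mathbb EX_i$. Apply Freedman's inequality. ∎

## 3. Reduction to a Poisson model

### 3.1 Statement

A *state* consists of a set $U\subseteq V$ of uncoloured vertices and, for each heavy pair $e\subseteq U$, a *weight* $w_e\in[0,B]$ and a status, *live* or *frozen*. A frozen pair is *charged* to both of its vertices, unless we specify just one. All other pairs in $U$ have weight $1$.

The *activity* $a_e$ equals $w_e$ if $e\subseteq U$ is light, or is heavy and live. Otherwise $a_e=0$. Write $a(\mathcal P)=\sum_{e\in\mathcal P}a_e$. Let $H(v)$ be the set of heavy pairs in $U$ containing $v$. For $u,v\in U$ put $A_{uv}=w_{uv}-1$, with $A_{vv}=0$. Let $\varphi(x)=x\log x-x+1\ge0$.

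Fix $\tau\in[1/B,1/10]$. There will be $T=\lceil 3\tau^{-1}\log K\rceil\le B^2$ rounds. In round $j=0,\dots,T-1$, put
$$\rho=\exp(-j\tau),\qquad n=\lceil2\tau q\sqrt\rho/\kappa\rceil,\qquad p=2\tau/n,\qquad\lambda=12\tau p.$$
With sums taken over all rounds,
$$p\le\frac{\kappa}{q\sqrt\rho}\le\frac{K^2}q,\qquad\sum n=O(q),\qquad\sum\lambda\le\frac{K^3}q,\qquad\sum\tau\rho^{3/2}\le1. \tag{3}$$

An *outcome* of a round is a set $U'\subseteq U$ together with finitely many *signals*, placed on pairs of positive activity. Each signal is *real* or *fake*. In the *ideal outcome*, the following choices are all independent:

- each vertex of $U$ lies in $U'$ with probability $\exp(-\tau)$;
- each pair $g$ receives a Poisson number of signals with mean $\lambda a_g$;
- each signal is real with probability $1/2$.

An *update rule* gives each live heavy pair $e$ a new weight $w'_e\in[0,B]$ and a new status, as functions of the signals on $R(e)$. It must satisfy:

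- **(U1)** $\mathbb Ew'_e=w_e$ for the ideal outcome.
- **(U2)** If $\Gamma(e)$ receives a real signal, then $w'_e=0$ or $e$ becomes frozen.

Frozen pairs do not change. The next state is obtained by updating and restricting to $U'$. In particular, an activity that is zero stays zero.

For $v\in U$ and $r\le3$, a *$v$-statistic of order $r$* is a sum over tuples $(e_1,\dots,e_r)$ with $e_1\in H(v)$ and $e_i\in R(e_1)$ for $i>1$. Each term is at most $B^4$ in absolute value. It depends only on the signals on $\bigcup R(e_i)$ and on which vertices of $(\bigcup e_i)\setminus\{v\}$ lie in $U'$.

For a usable pair $g\subseteq N(v)$, put
$$\ell_v(g)=\frac1s+\frac{|\{u\in N(g):uv\text{ is light}\}|}{t}\le2.$$
Then $\sum_g\ell_v(g)\le\Delta^2/s$. Define
$$\Sigma_1(v)=\sum_{g\subseteq N(v)}a_g\ell_v(g),\qquad\Sigma_2(v,v')=\sum_{u\in U,\ u>\max(v,v')}A_{uv}A_{uv'}.$$
A state with $U=V$ is *balanced* if $\Sigma_1(v)\le2\Delta^2/s$ for all $v$, and $|\Sigma_2(v,v')|\le q\Delta^{-1/21}$ whenever $v,v'$ are not close.

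A *strategy* specifies $R$, $\tau$ and a balanced initial state. In each round it may first freeze some pairs. It then chooses an update rule and $O(1)$ $v$-statistics for each $v\in U$. An outcome is *typical* if every chosen statistic of order $r$ is within $q^r\Delta^{-1/21}$ of its ideal mean.

**Proposition 4.** Suppose a strategy guarantees the following at each update, for all $v\in U$, provided that all earlier outcomes were typical:

- **(C1)** The frozen pairs charged to $v$ have total weight at most $1/(200p)$.
- **(C2)** $\sum_{e\in H(v)}\varphi(w_e)\le(\log B)/(100p)$.
- **(C3)** $\lambda\sum_{e\in H(v)}a_e\,a(\Gamma(e))\le q/s$.

Then $\chi_a(G)=O(q)$.

The rest of this section proves the proposition. We construct typical outcomes, colouring $U\setminus U'$ with $n$ new colours in each round. We maintain three invariants, which hold initially and are preserved by freezing.

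- **(I1)** Each vertex has at most $3\rho q$ forbidden partners in $U$, and $|N(e)\cap U|\le2\rho t$ for every usable $e$.
- **(I2)** $\Sigma_1(v)\le3\rho^2\Delta^2/s$ for all $v\in V$.
- **(I3)** $|\Sigma_2(v,v')|\le q\Delta^{-1/25}$ for all $v,v'\in U$ that are not close.

### 3.2 One colour class

**Lemma 5.** Under (C1), (C2), (I1) and (I3), there is a random set $I\subseteq U$ such that:

1. $I$ contains no forbidden pair and at most four vertices of any neighbourhood;
2. $\mathbb P(v\in I)=p/2$ for all $v\in U$;
3. $\mathbb P(g\subseteq I)\le3p^2a_g$ for every usable $g$;
4. $\mathbb P(S\subseteq I)\le(Bp)^{|S|}$ for all $S\subseteq U$.

Whether $v\in I$ is determined by independent variables within distance $O(B)$ of $v$.

*Proof.* Start with $x_v=p$ for all $v\in U$, and visit $U$ in order. Write $x_v(u)$ for the value of $x_v$ just before the visit to $u$. At that visit, put $\pi_u=x_u(u)$ if $x_u(u)\le Bp$, and $\pi_u=0$ otherwise. *Select* $u$ with probability $\pi_u$, and let $\xi_u$ indicate selection. For every $v>u$, multiply $x_v$ by
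$$m_{uv}=1+\frac{(\xi_u-\pi_u)A_{uv}}{1-\pi_u}.$$
This factor is nonnegative, has conditional mean $1$, and equals $w_{uv}$ if $u$ is selected. So each $x_v$ is a martingale. The process is local as claimed, because $A_{uv}\ne0$ only for vertices at distance two in different blocks.

*Bad pairs.* Put
$$C_{uv}=\sum_{z<\min(u,v)}\frac{\pi_zA_{zu}A_{zv}}{1-\pi_z},$$
and call $uv$ *bad* if $C_{uv}>1$. Fix $v$ and let $f(z)=\mathbf 1_{z<v}\,\pi_zA_{zv}/(1-\pi_z)$. Then $|f|\le2B^2p$, the support of $f$ has size at most $sq$, and $C_{uv}=\sum_{z<u}f(z)A_{zu}$. By (I3) and the bound on close vertices,
$$\sum_uC_{uv}^2=\sum_{z,z'}f(z)f(z')\Sigma_2(z,z')\le(2B^2p)^2sq\left(sq^2\Delta^{-1/25}+\Delta sqB^2\right)\le q\Delta^{-1/30}.$$
Thus $v$ always lies in at most $q\Delta^{-1/30}$ bad pairs.

Let $u<v$. Up to the visit to $u$, the product $x_ux_v$ becomes a martingale when divided by the product of $1+\pi_zA_{zu}A_{zv}/(1-\pi_z)$ over the visited vertices $z$. The final denominator is at most $\exp(C_{uv})$. Hence
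$$\mathbb E\big[x_u(u)x_v(u)\mathbf 1_{uv\text{ not bad}}\big]\le3p^2. \tag{4}$$
Selecting $u$ multiplies the martingale $x_v$ by $w_{uv}$, and $\pi_v\le x_v(v)$. So
$$\mathbb P(u,v\text{ are selected and }uv\text{ is not bad})\le3p^2w_{uv}. \tag{5}$$

*Selection probability.* For a constant $y\ge0$ and a nonnegative variable $m$ of mean $1$,
$$\mathbb E\varphi(ym)=\varphi(y)+y\,\mathbb E\varphi(m). \tag{6}$$
Since $\varphi(1+x)\le x^2$, it follows that
$$\mathbb E\varphi(x_v(v)/p)\le\frac1p\sum_{u<v}\mathbb E\Big[x_v(u)\big(\pi_u\varphi(w_{uv})+2\pi_u^2A_{uv}^2\big)\Big].$$
The terms containing $\pi_u^2$ total $o(1)$. Among the other terms, pairs that are not bad contribute at most $0.03\log B$, by (4) and (C2). For bad pairs, the martingale property lets us replace $x_v(u)$ by $x_v(v)$, so they contribute at most $B^3pq\Delta^{-1/30}=o(1)$. As $\varphi(y)\ge y(\log B-1)$ for $y>B$,
$$\mathbb P(v\text{ is selected})=p-\mathbb E\big[x_v(v)\mathbf 1_{x_v(v)>Bp}\big]\ge0.9p.$$

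*Deletion.* Simultaneously delete every selected vertex $v$ for which one of the following holds.

- Some later selected $u$ forms a bad pair with $v$. The later bad partners are known at the visit to $v$, so this has probability at most $p\cdot Bp\cdot q\Delta^{-1/30}=o(p)$.
- For some selected $u$, the pair $uv$ is not bad, and is forbidden or charged to $v$. By (5), (I1) and (C1), this has probability at most $3p^2(3\rho q+1/(200p))\le p/10$.
- Some neighbourhood contains $v$ and four other selected vertices. This has probability at most $\Delta^5(Bp)^5=o(p)$.

Each vertex remains with probability at least $p/2$, and no bad, forbidden or frozen pair remains. Thin independently to make the probabilities exactly $p/2$. Property 3 follows from (5), and property 4 from $\pi_u\le Bp$. ∎

### 3.3 One round

Take independent copies $I_1,\dots,I_{2n}$ of $I$. Let $E_i$ consist of the usable pairs inside $I_i$, together with further pairs added independently so that $\mathbb P(g\in E_i)=3p^2a_g$. Put a signal on each member of $E_i$, real if $i\le n$ and fake otherwise. Give $v$ the first new colour $i\le n$ with $v\in I_i$, and let $U'$ be the set of vertices still uncoloured.

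The expected numbers of real and of fake signals on $g$ are both $\lambda a_g/2$. The expected number of $i\le n$ with $v\in I_i$ is $\tau$.

Call vertices and pairs *items*. A *statistic of size $m$* is a sum of at most $m$ terms with these properties:

- each term is at most $B^4$ in absolute value;
- each term depends only on the signals on at most three sets $R(e)$ and on the membership in $U'$ of at most five vertices;
- each item is relevant to at most $m\Delta^{-1/2}$ terms.

A $v$-statistic of order $r$ is a statistic of size $sq(Bq)^{r-1}$. Indeed, by (2) each item is relevant to an $O(Bt/q)$ fraction of that many terms. For example, if a given pair $h$ lies in $R(e_2)$, there are at most $Bq$ choices for $e_2$ and then at most $Bt$ for $e_1$.

**Lemma 6.** Outside a negligible event, a statistic of size $m$ is within $m\Delta^{-1/20}$ of its ideal mean.

*Proof.* Let $Y_i=I_i\cup E_i$. By Lemma 5, any $k$ items spanning $r$ vertices all belong to $Y_i$ with probability at most
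$$2^k(Bp)^r. \tag{7}$$

A term has at most $3Bq$ relevant pairs, and at most $3Bt$ of them contain a given vertex. By (7), the expected number of its items in $Y_i$ is at most $B^5/q$. The expected number of ordered pairs of distinct such items is at most $\Delta^{-1/2}/q$. Compare the probabilities of seeing no item or exactly one given item. This shows that the item counts in $Y_i$ are within total variation distance $O(\Delta^{-1/2}/q)$ of independent Poisson variables with the same means. Summing over $i$, the actual and ideal means of the term differ by $O(B^4\Delta^{-1/2})$.

For concentration, let $\omega(x)$ be the number of terms to which item $x$ is relevant, divided by $m$. Apply Lemma 3 to the statistic divided by $mB^4$, with $X_i=2\sum_{x\in Y_i}\omega(x)$. We have $\sum_i\mathbb EX_i=O(B^5)$.

Expand $\mathbb EX_i^k$ using (7), and sum over the $k$ items in turn. An item adds zero, one or two new vertices. Apart from the factors $2$, these three cases contribute at most
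$$4k^2\Delta^{-1/2},\qquad(6kBt+5)Bp,\qquad3Bq(Bp)^2.$$
So $\mathbb EX_i^k\le(20k^2\Delta^{-1/2})^k$. Taking $k=\lceil\Delta^{1/10}\rceil$ gives $\mathbb P(X_i>\Delta^{-1/4})\le\exp(-k)$. Lemma 3 now applies. ∎

We use the local lemma to avoid all the negligible events in this subsection at once. In particular, the outcome is typical.

**The invariants.** The new values in (I1) are statistics of sizes $2q$ and $t$. Their ideal means are $\exp(-\tau)$ times the old values. The new $\Sigma_1(v)$ is a statistic of size $\Delta^2$, with ideal mean at most $\exp(-2\tau)\Sigma_1(v)$ by (U1). The errors accumulated over $T\le B^2$ rounds fit within (I1) and (I2).

The new $\Sigma_2(v,v')$ is a statistic of size $sq$. Suppose $uv,uv'$ are heavy and $u$ is not tangled. Then $R(uv)\cap R(uv')$ receives an ideal signal with probability at most $\lambda Bq\Delta^{-1/10}$. Hence $|\mathrm{Cov}(w'_{uv},w'_{uv'})|\le\Delta^{-1/11}$. If $v,v'$ are not close, the covariances at tangled vertices total at most $B^2q\Delta^{-1/10}$ in absolute value. So $|\Sigma_2(v,v')|$ grows by at most $2q\Delta^{-1/21}$ per round, which gives (I3).

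**Monochromatic pairs.** Let $m(v)$ be the sum of $\ell_v(g)$ over all monochromatic pairs $g\subseteq N(v)$ created so far. Its increase in a round is at most $\sum_{i\le n}\sum_{g\subseteq I_i\cap N(v)}\ell_v(g)$. The $n$ summands are independent and lie in $[0,12]$. By (I2), their total mean is at most $36\kappa\tau\rho^{3/2}t/s$. Exceeding this by $\Delta^{1/2}$ is negligible. By (3), we therefore always have
$$m(v)\le t/s. \tag{8}$$
Consequently $N(v)$ contains at most $t$ monochromatic pairs, and at most $d/s$ light pairs at $v$ conflict with a monochromatic pair.

By (C3) and Lemma 6, we may also require, for $v\in U$,
$$\sum_{e\in H(v)}a_e\,\mathbf 1[\Gamma(e)\text{ receives a signal in this round}]\le2q/s. \tag{9}$$

**Spoilt vertices.** Order the colours by round and then by index. Call a coloured vertex $v$ *spoilt* if its colour and some earlier colour induce a subgraph containing a cycle of length at most $8$ through $v$, or a nine-vertex path starting at $v$. Every two-coloured cycle contains a spoilt vertex.

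Expose $Y_1,Y_2,\dots$ in order. Suppose that (8) and (9) hold at $v$ for everything exposed before $Y_i$. We bound the conditional probability that $v$ gets colour $i$ and is spoilt.

- For a 4-cycle, some usable pair $uv\subseteq I_i$ conflicts with an earlier monochromatic pair. If $uv$ is heavy and $a_{uv}>0$, then by (U2) that earlier pair comes from the present round. By Lemma 5, (8) and (9), the probability is at most $3p^2(d+2q)/s\le4pK^{-5}$.
- For a $2k$-cycle with $k\ge3$, there are at most
$$t\,(4\Delta)^{k-2}\,t \tag{10}$$
candidates. To see this, choose the monochromatic pair of neighbours of $v$, walk around the cycle, and choose the last vertex as a common neighbour of a usable pair. For $k=3,4$, multiplying by $(Bp)^k$ gives at most $p\Delta^{-1/4}$.
- For a path, the probability is at most $\Delta^2(4\Delta)^3(Bp)^5\le p\Delta^{-1/4}$.

The total is at most $5pK^{-5}$.

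For a usable pair $e$, count the newly spoilt vertices of $N(e)$, stopping the count if (8) or (9) fails at a vertex of $N(e)\cap U$. Each colour contributes at most $4$, and the conditional means sum to at most $10\tau tK^{-5}$. By Freedman's inequality, exceeding $11\tau tK^{-5}$ is negligible. In the chosen outcome the count never stops, because the left sides of (8) and (9) only increase during the exposure. Over all rounds, each $N(e)$ therefore acquires at most $t/K^3$ spoilt vertices.

### 3.4 Finishing the colouring

After $T$ rounds we have used $O(q)$ colours. Uncolour the spoilt vertices, and let $U^*$ be the set of all uncoloured vertices. The partial colouring is now acyclic. By (I1), $|N(e)\cap U^*|\le3t/K^3$ for every usable $e$.

Colour $U^*$ independently and uniformly with $q'=\lceil100q\rceil$ fresh colours. The result is acyclic if we avoid the following events.

1. Two vertices $u,v\in U^*$ get the same colour, where $uv$ is forbidden or $N(uv)$ contains an old monochromatic pair. Each vertex is in at most $2q+t\cdot3t/K^3=5q$ such events, each of probability $1/q'$.
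2. For some $k\ge3$, a $2k$-cycle alternates between an old colour and $U^*$, and its $k$ vertices in $U^*$ get the same colour. By (10), each vertex is in at most $t^2(4\Delta)^{k-2}$ such events, each of probability $q'^{\,1-k}$.
3. For some $k\ge2$, a $2k$-cycle in $U^*$, in which vertices two steps apart form usable pairs, has both alternate classes monochromatic. Each vertex is in at most $3\Delta^{2k-2}t/K^3=3q^2\Delta^{2k-4}$ such events, each of probability $q'^{\,2-2k}$.

For an event $\mathcal E$ involving $r$ vertices of $U^*$, put $x_{\mathcal E}=2^r\mathbb P(\mathcal E)$. At any vertex these numbers sum to at most $20/100+48/100^2+o(1)<1/2$. So the product of $1-x_{\mathcal E'}$ over the events sharing a vertex with $\mathcal E$ is at least $2^{-r}$. The general local lemma applies, and Proposition 4 follows. ∎

## 4. Proof of Theorem 2

From now on, expectations concerning a round refer to the ideal outcome, and primes denote new values. When tracking a quantity at $v$, we treat $v$ as remaining uncoloured, since otherwise the quantity is no longer needed.

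Take $K=(\log\Delta)^{1/3}$, $R=\Gamma$ and $\tau=1/B$. Start with all heavy pairs live and of weight $1$. This state is balanced.

For a live heavy pair $e$, put $r_e=\lambda a(\Gamma(e))/2$ and
$$w'_e=w_e\exp(r_e)\,\mathbf 1[\Gamma(e)\text{ receives no real signal}].$$
Freeze $e$ if $w'_e>\sqrt B$. All activities are then at most $\sqrt B$, so $r_e=o(1)$ and $w_e'\le B$. Conditions (U1) and (U2) hold.

Choose as statistics the new values of
$$Q_v=\sum_{e\in H(v)}a_e\,a(\Gamma(e)),\qquad\Phi_v=\sum_{e\in H(v)}\varphi(w_e).$$
For live heavy pairs $e,f$,
$$\mathbb E[w'_ew'_f]=w_ew_f\exp\!\big(\tfrac12\lambda a(\Gamma(e)\cap\Gamma(f))\big)\le w_ew_f\big(1+\lambda a(\Gamma(e)\cap\Gamma(f))\big).$$

There are at most $\Delta^{13/5}t^2$ pairwise conflicting triples $(e,f,g)$ with $v\in e$. Indeed, choose $x\in f$ in at most $\Delta$ ways. Choose $y\in g$, a common neighbour of the edge $vx$, in at most $\Delta^{4/5}$ ways. Choose the other vertex of $e$, a common neighbour of the edge $xy$, in at most $\Delta^{4/5}$ ways. The last two vertices lie in $N(e)$.

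Each term of $Q_v$ involves three vertices other than $v$. Therefore
$$\mathbb EQ'_v\le\exp(-3\tau)Q_v+\lambda B^{3/2}\Delta^{13/5}t^2\le\exp(-3\tau)Q_v+q^2\Delta^{-1/21}.$$
By (1), typical outcomes thus keep $Q_v\le2\rho^3qd$. This gives (C3), since $\lambda Q_v\le24K^5q/B$.

By (6), $\mathbb E\varphi(w'_e)=\varphi(w_e)+w_er_e$ for live $e$. Hence
$$\mathbb E\Phi'_v=\exp(-\tau)(\Phi_v+\lambda Q_v/2).$$
In a typical round, $\Phi_v/\rho$ therefore grows by at most $12\kappa\tau\rho^{3/2}d+2K^3q\Delta^{-1/21}$. It starts at $0$, so (3) gives $\Phi_v\le13\kappa\rho d$. Thus
$$p\,\Phi_v\le13\kappa^2\log\Delta\le10^{-4}\log B,$$
which proves (C2). A frozen pair has $\varphi(w_e)\ge w_e(\frac12\log B-1)$, so (C1) follows too. Proposition 4 completes the proof. ∎

## 5. Proof of Theorem 1

In general, two conflicting pairs may have many common conflicts, and then $Q_v$ can grow under the rule above. We group such pairs into *cells*. Inside a cell we use an update that conserves its total activity. Such an update exists because usable pairs are non-edges of $G$.

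### 5.1 Parameters

Let $K=\lfloor(\log\log\log\log\Delta)^{1/15}\rfloor$, and put
$$z=3K^{13},\qquad D=K^78^z,\qquad k=sK^3D,\qquad M=2^k,\qquad\mu=2ksK^3M^2,$$
$$\Lambda=K^3(3+2^{z+2}sk\mu),\qquad\tau=\Lambda^{-3},\qquad\zeta=\tau^2.$$
Let $\beta_1=1$. For $i=1,\dots,M$, put $\alpha_i=\beta_i/(2DK^3M^2)$. Let $W_i$ be the result of applying the map $W\mapsto4W^3/\alpha_i^2$ exactly $T$ times to $(\mu/\beta_i)^k$, and put
$$\beta_{i+1}=\frac{\zeta}{20k^2W_i^{3k+2}}. \tag{11}$$

We have $k\le\exp(7K^{13})$, $\Lambda\le M^3$, $T\le M^{10}$, and $\log(M/\beta_{i+1})\le4^T\log(M/\beta_i)$. Hence
$$\log(1/\beta_{M+1})\le\exp(M^{12})\le\exp\exp\exp(K^{14})\le\sqrt{\log\Delta}.$$
So all these parameters and their reciprocals are at most $\exp(\sqrt{\log\Delta})=\Delta^{o(1)}$. Also, $\Lambda$ exceeds every fixed power of $K$, and
$$T\le4\Lambda^3\log K,\qquad T\zeta=o(1),\qquad\lambda\Lambda d\le12K^5\Lambda^{-2}. \tag{12}$$

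### 5.2 Labels

Make each usable pair a *label* independently with probability $D/d$. For heavy $e$, let $\sigma(e)$ be the set of labels in $\Gamma(e)$, and call $e$ *ordinary* if $|\sigma(e)|\le k$. Put
$$\Gamma_0(e)=\{f\in\Gamma(e):f\text{ is light, or }\sigma(e)\cap\sigma(f)=\emptyset\}.$$
A *triad at $v$* is a triple $(e,f,g)$ with $e,f$ heavy, $v\in e$, $f\in\Gamma_0(e)$ and $g\in\Gamma_0(e)\cap\Gamma_0(f)$.

We fix the labels so that, for every $v$:

- **(L1)** At most $2q/K^3$ heavy pairs at $v$ are not ordinary.
- **(L2)** There are at most $2qd^2/D$ triads at $v$.
- **(L3)** At most $D\Delta^2/d=Dq/t$ labels lie inside $N(v)$.

This is possible for the following reasons. The mean in (L1) is at most $sqD/k=q/K^3$. The count in (L2) is at most
$$\sum_{\text{heavy }e\ni v}\ \sum_{f\in\Gamma(e)}|\Gamma(e)\cap\Gamma(f)|\,\mathbf 1[\Gamma(e)\cap\Gamma(f)\text{ contains no label}].$$
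This has mean at most $qd^2/D$, by (1) and the inequality $x\exp(-Dx/d)\le d/D$. Divide these two sums by $sq$ and $qd^2$ respectively. One label then changes either by at most $t/q$, and Lemma 3 applies with $\sum\mathbb EX_i\le D$. Failure of (L3) is negligible by Chernoff's bound. Now apply the local lemma.

Let $R(e)$ consist of $\Gamma(e)$ and, if $e$ is ordinary, all ordinary pairs sharing a label with $e$. The pairs having label $h$ lie in $\Gamma(h)$, so $R$ is a nearness relation.

### 5.3 Cells and the initial state

For a nonempty set $J$ of labels, put $\nu(J)=1$ if $|J|=1$, and otherwise
$$\nu(J)=\frac{|\{\text{ordinary }e:J\subseteq\sigma(e)\}|}{d}.$$
For ordinary $e$, the set $\sigma(e)$ has fewer than $M$ nonempty subsets. So we can give $e$ a *scale* $i\le M$ such that none of these subsets has $\nu(J)\in[\beta_{i+1},\beta_i)$.

Partition $\sigma(e)$ into as few sets $J$ with $\nu(J)\ge\beta_i$ as possible. The resulting objects $c=(J,i)$ are the *cells of $e$*. Let $P_c$ be the set of pairs having $c$ as a cell. Then $|P_c|\le\nu(J)d$, and the following hold.

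- **(P1)** If $c\ne c'$ and $P_c\cap P_{c'}\ne\emptyset$, then $c,c'$ have the same scale $i$, and $|P_c\cap P_{c'}|<\beta_{i+1}d$. Indeed, minimality gives $\nu(J\cup J')<\beta_i$, and the choice of scale then gives $\nu(J\cup J')<\beta_{i+1}$.
- **(P2)** For a label $h$ and a scale $i$, the cells $(J,i)$ with $h\in J$ satisfy $\sum\nu(J)\le1+M\le2M$. This holds because each of the at most $d$ ordinary pairs in $\Gamma(h)$ is counted at most $M$ times. In particular, there are at most $2M/\beta_i$ such cells.

*Keep* each cell $(J,i)$ independently with probability $\nu(J)/\mu$. For ordinary $e$, put
$$w_e=\prod_{c\text{ a cell of }e}\frac{\mathbf 1[c\text{ is kept}]}{\mathbb P(c\text{ is kept})}.$$
This has mean $1$, and is at most $(\mu/\beta_i)^k$ at scale $i$. Freeze $e$ if some kept cell that is not a cell of $e$ contains a label of $e$. Give each non-ordinary heavy pair weight $1$ and freeze it.

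For ordinary $e$, put
$$R^*(e)=\Gamma_0(e)\cup\bigcup_{c\text{ a cell of }e}P_c\subseteq R(e).$$
The set $\Gamma_0(e)$ is disjoint from these $P_c$. Moreover,
$$\text{if }a_e>0,\ a_g>0\text{ and }g\in\Gamma(e),\text{ then }g\in R^*(e). \tag{13}$$
Indeed, if $g\notin\Gamma_0(e)$, then $e$ and $g$ share a label. The cell of $g$ containing it was kept, so it is a cell of $e$, since $e$ was not frozen.

Each pair has a counter $y_e$, initially $0$ and always $0$ for light pairs. Put $b_e=2^{-y_e}a_e$. We track
$$\Psi_v=\sum_{e\in H(v)}(1+y_e)a_e,\qquad Q_v=\sum_{e\in H(v)}a_e\,a(\Gamma_0(e)),$$
$$S_v=\sum_{e\in H(v)}b_e\sum_{c\text{ a cell of }e}a(P_c),\qquad\Theta_v=\sum_{(e,f,g)\text{ a triad at }v}b_eb_fb_g.$$

Pairs with disjoint sets of cells have independent weights. So the initial means of $\Psi_v,Q_v,\Theta_v$ are at most $sq$, $qd$ and $2qd^2/D$.

If $e,f$ share only the cell $(J,i)$, then $\mathbb E[w_ew_f]=\mu/\nu(J)$. For given $e$ and $c$, the pairs $f\in P_c$ sharing a further cell with $e$ contribute at most $k\beta_{i+1}dW_i^2\le d$. So $\mathbb ES_v\le2sk\mu qd$.

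By (P2), the frozen ordinary pairs at $v$ have expected total weight at most $sq\cdot2kM^2/\mu=q/K^3$.

Finally, $\mathbb E\Sigma_1(v)\le\Delta^2/s$. If $u$ is not tangled for $v,v'$, then $uv$ and $uv'$ share no cell, so $\mathbb E[A_{uv}A_{uv'}]=0$.

In all these sums, each term is at most $\Delta^{o(1)}$ in absolute value and, by (P2), depends on $\Delta^{o(1)}$ cells. A cell $(J,i)$ affects only pairs in $\bigcup_{h\in J}\Gamma(h)$. As in Section 3.3, it therefore affects at most $m\Delta^{-1/2}$ terms, where $m=sq(Bq)^{r-1}$ for a sum of order $r$ and $m=\Delta^2$ for $\Sigma_1$.

Lemma 3 and the local lemma now give a balanced initial state in which, for all $v$,
$$\Psi_v\le2sq,\qquad Q_v\le2qd,\qquad S_v\le3sk\mu qd,\qquad\Theta_v\le3qd^2/D, \tag{14}$$
and, using (L1), the weight charged to $v$ is at most $4q/K^3$.

### 5.4 The update rule

Let $r_c(x)$ be the total activity of the pairs in $P_c$ that contain the vertex $x$. At the start of each round, perform these steps in order.

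- **(F1)** Freeze all live heavy pairs with $y_e\ge z$.
- **(F2)** Simultaneously freeze all live heavy pairs with $a(R^*(e))>\Lambda d$.
- **(F3)** While some cell $c$ of scale $i$ and some vertex $x$ satisfy $0<r_c(x)<\alpha_it$, freeze the live pairs of $P_c$ containing $x$, and charge them to $x$ only.

For $g,e\in P_c$ of positive activity, define the symmetric kernel
$$\theta_c(g,e)=\frac{a(P_c)}2\sum_{\substack{x\in g,\ y\in e\\ xy\in P_c}}\frac{a_{xy}}{r_c(x)r_c(y)}.$$
If $g$ and $e$ conflict, then every $xy$ with $x\in g$ and $y\in e$ is an edge of $G$, so $\theta_c(g,e)=0$. Also,
$$\sum_{g\in P_c}a_g\theta_c(g,e)=\frac{a(P_c)}2\sum_{y\in e}\ \sum_{x:\,xy\in P_c}\frac{a_{xy}}{r_c(y)}=a(P_c). \tag{15}$$

Pairs of zero activity do not change. For heavy $e$ with $a_e>0$, define $X_e$ from the signals on $R^*(e)$ as follows.

- If there is no signal, put $X_e=1$.
- If there is exactly one signal and it lies on $\Gamma_0(e)$, put $X_e=0$ if it is real. If it is fake, put $X_e=2$ and increase $y_e$ by $1$.
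- If there is exactly one signal, on a pair $g$ belonging to $P_c$ for exactly one cell $c$ of $e$, put $X_e=\theta_c(g,e)$.
- In all other cases, put $X_e=1$ and freeze $e$.

Set $w'_e=w_eX_e/\mathbb EX_e$. Then (U1) holds. Condition (U2) follows from (13) and the vanishing of $\theta_c$ on conflicts.

We check by induction on the round that all weights and kernels at scale $i$ are at most $W_i$. Suppose the current weights are at most the current iterate $W$ in the definition of $W_i$. By (F3), $\theta_c\le2W^2/\alpha_i^2\le W_i$. By (15), only pairs lying in two cells of $e$ can make $\mathbb EX_e$ differ from $1$. So (P1), (11) and $\lambda d\le1$ give
$$|\mathbb EX_e-1|\le\lambda k^2\beta_{i+1}dW_i^2\le\zeta. \tag{16}$$
The new weights are therefore at most $4W^3/\alpha_i^2$, as required.

### 5.5 Expected changes

Let $\widehat X_e=X_e$ if $e$ stays live, and $\widehat X_e=0$ otherwise. By (16), $a'_e\le(1+2\zeta)a_e\widehat X_e$.

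Let $\eta_e$ be the product, over the signals on $\Gamma_0(e)$, of $0$ for a real signal and $2$ for a fake one. For a cell $c$ of $e$, let $\gamma_c(e)=\theta_c(g,e)$ if $P_c$ receives exactly one signal and it lies on $g$. Otherwise let $\gamma_c(e)=1$. Put $\gamma(e)=\prod_c\gamma_c(e)$. For light pairs, set all these multipliers to $1$. The rule gives
$$\widehat X_e\le\eta_e\gamma(e),\qquad2^{y_e-y'_e}\widehat X_e\le\gamma(e). \tag{17}$$
By (15) and symmetry,
$$\mathbb E\gamma_c(e)=1,\qquad\sum_{f\in P_c}a_f\gamma_c(f)=a(P_c)\ \text{ in every outcome}. \tag{18}$$

*Distinct cells are almost independent.* Consider the product of $\gamma(e)$ over at most three pairs. Factors of different scales involve disjoint sets of pairs, so they are independent. At scale $i$, compare with the experiment in which each cell receives its own independent Poisson signals. Couple the two experiments outside the intersections of the sets $P_c$. By (P1), they differ with probability at most $18k^2\beta_{i+1}W_i$. The product at this scale is at most $W_i^{3k}$. By (11), its two expectations differ by at most $\zeta$.

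*Change in $\Theta_v$.* No two pairs of a triad share a cell. By (17) and (18),
$$\mathbb E\Theta'_v\le(1+O(\zeta))\Theta_v.$$

*Change in $Q_v$.* Let $f\in\Gamma_0(e)$ be heavy. Given the positions of the signals, $\eta_e\eta_f$ has mean $2^j$, where $j$ is the number of signals on $\Gamma_0(e)\cap\Gamma_0(f)$. This set is disjoint from $P_c$ for every cell $c$ of $e$ or $f$, so $j$ is independent of $\gamma(e)\gamma(f)$. By (F2) and (12),
$$\mathbb E2^j=\exp\big(\lambda a(\Gamma_0(e)\cap\Gamma_0(f))\big)\le1+2\lambda a(\Gamma_0(e)\cap\Gamma_0(f)).$$
The pairs $e,f$ share no cell, and $a_g\le2^zb_g$ for all $g$ by (F1). Terms with light $f$ do not increase in expectation. Hence
$$\mathbb EQ'_v\le(1+O(\zeta))\big(Q_v+2\lambda8^z\Theta_v\big).$$

*Change in $S_v$.* Given the positions of the signals, $\eta_f$ has mean $1$. So if $e,f$ share exactly one cell $c$, then (17) gives
$$\mathbb E[b'_ea'_f]\le(1+O(\zeta))\,b_ea_f\big(\mathbb E[\gamma_c(e)\gamma_c(f)]+\zeta\big).$$
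By (18), the sum over such $f$ is at most $(1+O(\zeta))b_e\,a(P_c)$. The terms in which $f$ shares several cells with $e$ total at most $k^2\beta_{i+1}dW_i^2\le\zeta d$ for each $e$. Hence
$$\mathbb ES'_v\le(1+O(\zeta))S_v+\zeta sqd.$$

*Change in $\Psi_v$.* The counter $y_e$ increases with probability at most $\lambda a(\Gamma_0(e))/2$, and in that case $a'_e\le4a_e$. By (U1),
$$\mathbb E\Psi'_v\le\Psi_v+2\lambda Q_v.$$

*Newly frozen weight.* The update freezes $e$ with probability at most $(\lambda\Lambda d)^2+\zeta$, by (F2) and (P1). In that case $w'_e\le2a_e$. So the weight frozen at $v$ by the update has mean at most
$$2\Psi_v\big((\lambda\Lambda d)^2+\zeta\big). \tag{19}$$

### 5.6 Verifying the conditions

Choose as statistics the new values of $\Psi_v,Q_v,S_v,\Theta_v$ and the weight frozen at $v$ by the update. Assume all outcomes are typical.

We claim that for $\Psi_v,Q_v,S_v,\Theta_v$, the initial value plus all increases so far is at most, respectively,
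$$3sq,\qquad3qd,\qquad4sk\mu qd,\qquad4qd^2/D. \tag{20}$$
Freezing never increases these quantities. Argue by induction from (14). The terms involving $\zeta$ and the deviations from the ideal means total $o(1)$ times the respective bounds. By (3), the remaining increases of $\Psi_v$ total at most $6K^6q=o(sq)$. Those of $Q_v$ total at most
$$2\cdot\frac{K^3}q\cdot8^z\cdot\frac{4qd^2}D=\frac{8qd}K.$$
This proves (20).

We next bound the weight charged to $v$ over all rounds.

- Freezing $e\ni v$ in (F1) lowers $\Psi_v$ by at least $za_e$. By (20), this step charges at most $3sq/z=q/K^3$.
- Freezing $e\ni v$ in (F2) removes a contribution of at least $\Lambda da_e$ from $Q_v+2^zS_v$. By (20) and the choice of $\Lambda$, this step charges at most $q/K^3$.
- By (L3) and (P2), at most $2MDq/(\beta_it)$ cells of scale $i$ have a pair containing $v$. Each triggers (F3) at $v$ at most once, because $r_c(v)$ then stays zero. So this step charges at most $\sum_i\alpha_it\cdot2MDq/(\beta_it)=q/K^3$.
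- By (12), (19) and (20), the updates charge at most $q/K^3$.

Including the initial state, the total is at most $8q/K^3\le1/(200p)$. This is (C1).

The pairs of $H(v)$ therefore have total weight at most $4sq$. Every weight satisfies $\varphi(w_e)\le1+w_e\sqrt{\log\Delta}$. So the sum in (C2) is at most $5sq\sqrt{\log\Delta}$, which is less than $(\log B)/(100p)$.

Finally, by (13), (F2), (20) and (12), the left side of (C3) is at most $\lambda\Lambda d\cdot3sq\le q/s$.

Proposition 4 gives $\chi_a(G)=O(q)=O(\Delta^{4/3}/K)$, which proves Theorem 1. ∎
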